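\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Rational torsion on Jacobians using symmetric polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11G30, 14H40, 14M25}
\keywords{Jacobian, rational torsion point, lattice polygon}

\begin{abstract}
For every integer $N\geq 2$ we construct curves over $\Q$ of genus $O((\log N)^{19})$ whose Jacobians have a rational point of order $N$. The curves are associated to centrally symmetric lattice polygons, and the order of the point is read off from the area of the polar polygon. We work out an explicit sequence of examples in which the order exceeds $\exp(g^{1/3}/4)$, where $g$ is the genus. Finally, we use fibre products to treat arbitrary finite abelian groups.
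\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a curve of genus $g$ over $\Q$, and suppose that its Jacobian $JX$ has a rational point of order $N$. Every $N$ occurs for some $X$. For odd $N$, for instance, one can take $y^2+y=x^N$, of genus $(N-1)/2$. The torsion conjecture predicts that $g$ must tend to infinity with $N$. If $JX$ has good reduction at $3$, the Weil bound gives $N\leq (1+\sqrt3)^{2g}$, so that $g$ is at least a constant multiple of $\log N$. This leaves a wide gap, and raises the question of how small the genus can be for a given $N$.

Flynn \cite{F1,F2} conjectured that all orders up to a fixed multiple of $g$ occur in genus $g$, and Lepr\'evost \cite{L2} proved this for orders up to $3g$. Both authors also found hyperelliptic curves realizing certain orders quadratic in $g$ (see \cite{F1,F2,L1}). More recently, Kuru and Sadek \cite{KS} reached $4g^2+2g-2$. Modular curves have large cuspidal torsion groups \cite{KL}, but the orders of these are dictated by generalized Bernoulli numbers. As far as we know, no construction valid for all $N$ has given a genus smaller than a fixed power of $N$, even if arbitrary abelian varieties are allowed in place of Jacobians.

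Our main result is that a power of $\log N$ suffices.

\begin{thm}\label{thm1.1}
There is an absolute constant $\kappa$ with the following property. For every $N\geq 2$ and every $g\geq \kappa(\log N)^{19}$ there are infinitely many curves of genus $g$ over $\Q$, pairwise non-isomorphic over $\overline\Q$, whose Jacobians have a rational point of order exactly $N$.
\end{thm}

In other words, for some $c>0$, \emph{every} integer up to $\exp(cg^{1/19})$ is the order of a rational point on a Jacobian of dimension $g$. In particular, the primes which occur as such orders admit no polynomial bound in $g$. We do not reach genus $O(\log N)$, and we have not tried to optimize the exponent $19$. We make no claim about hyperelliptic or simple Jacobians.

To describe the curves, write $\chi^{(a,b)}=x^ay^b$. Let $\Delta=-\Delta$ be a convex lattice polygon with edge vectors $\pm v_1,\ldots,\pm v_k$, and consider the curve $X_t$ with affine equation
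\begin{equation}\label{eq1.1}
\prod_{i=1}^k\left(\chi^{v_i}+\chi^{-v_i}-c_i\right)=t,\qquad c_i\in\Q\setminus\{\pm2\}.
\end{equation}
The area of the polar polygon of $\Delta$ is naturally a sum of $k$ positive rational numbers. Dividing the sum by the greatest common divisor of its terms gives an integer $n(\Delta)$, which we call the \emph{index} of $\Delta$.

\begin{thm}\label{thm1.2}
{\em (a):} For all but finitely many $t\in\Q$, the curve $X_t$ has genus at most $4\area(\Delta)$, and $JX_t$ has a rational point of order $n(\Delta)$.

{\em (b):} For every $N\geq2$ there is such a polygon $\Delta$, of area $O((\log N)^{19})$, whose index is divisible by $N$.
\end{thm}

Part (a) is proved in Section 3 (see Theorem \ref{torsion}). As in the work of Flynn, Lepr\'evost and Kubert--Lang, the torsion comes from functions whose divisors are supported on a small set. The gain comes from the fact that a sum of many fractions of small height can have a very large numerator. In Section 4 we compute this for polygons inscribed in two parabolas, which gives explicit curves with $n(\Delta)>\exp(g^{1/3}/4)$. Part (b) is proved in Section 5, by adding vertices to a suitable polygon so that each one changes the polar area by a prescribed amount.

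In the last section we deduce Theorem \ref{thm1.1} and extend it to non-cyclic groups. For this we embed a product of Jacobians into the Jacobian of a fibre product over $\P^1$, a technique due to Mumford \cite{M} for double coverings and developed by Carocca, Lange, Rodr\'{\i}guez and Rojas \cite{CLRR}.

\begin{thm}\label{thm1.3}
Every finite abelian group of exponent $N\geq2$ with $r$ generators is a subgroup of $JZ(\Q)$ for some curve $Z$ over $\Q$ of genus at most $\kappa^r(\log N)^{19r}$.
\end{thm}

Unless otherwise stated, curves are smooth, projective and geometrically connected. All constants implied by $O$ and $\ll$ are absolute.

\section{Preliminaries}

For $a,b\in\R^2$ we write $[a,b]=\det(a,b)$. By a \emph{symmetric polygon} we mean a convex polygon $\Delta=-\Delta$ with non-empty interior and vertices in $\Q^2$. It is a \emph{lattice} polygon if its vertices lie in $\Z^2$. We list its $2k$ vertices counterclockwise as $p_i$, $i\in\Z$, so that $p_{i+k}=-p_i$, and set
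$$
v_i=p_{i+1}-p_i,\qquad \lambda_i=[p_i,p_{i+1}],\qquad w_i=\frac{v_i}{\lambda_i},
$$
\begin{equation}\label{weight}
a_i=[w_{i-1},w_i]=\frac{[v_{i-1},v_i]}{\lambda_{i-1}\lambda_i}.
\end{equation}
We call $\lambda_i$ the \emph{determinant} of the edge from $p_i$ to $p_{i+1}$, and $a_i$ the \emph{weight} of the vertex $p_i$. Both are positive and have period $k$ in $i$. Let $\gamma(\Delta)$ be the positive generator of the group $\Z a_1+\cdots+\Z a_k\subset\Q$, and define
$$
A(\Delta)=a_1+\cdots+a_k,\qquad n(\Delta)=\frac{A(\Delta)}{\gamma(\Delta)}\in\Z .
$$
Up to a rotation, the $w_i$ are the vertices of the polar polygon of $\Delta$, and $A(\Delta)$ is its area. A rational dilation of $\Delta$ multiplies all weights by the same number, so it does not change the index $n(\Delta)$.

These definitions make sense for any closed polygonal path with all $\lambda_i>0$. If such a path winds once around the origin and all its weights are positive, then it is simple and turns left at each vertex. Hence it bounds a convex polygon. The following identity does not require convexity.

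\begin{lem}\label{key}
We have $w_{i-1}-w_i=a_ip_i$.
\end{lem}

\begin{proof}
Since $[p_i,w_{i-1}]=[p_i,w_i]=1$, the difference equals $ap_i$ for some scalar $a$. Applying $[\,\cdot\,,w_i]$ gives $a=a_i$.
\end{proof}

We use the following standard facts about curves on toric surfaces (see \cite{Kh} and \cite[Section 10.5]{CLS}).

\begin{prop}\label{toric}
Let $f$ be a Laurent polynomial in $x,y$ over a field of characteristic zero, with two-dimensional Newton polygon $P$. Let $X$ be the closure of $\{f=0\}$ in the toric surface of $P$; it may be singular or reducible. For an edge with primitive direction $u$, the terms of $f$ on that edge form a monomial times a polynomial in $\chi^u$. Suppose that for every edge the non-zero roots of this polynomial are simple.

Then $X$ is geometrically connected, and its arithmetic genus is the number of interior lattice points of $P$. It is smooth along the toric boundary, which it meets transversally in the points given by these roots. At such a point, $\chi^m$ has order $\pm[u,m]$, where the sign depends only on the edge.
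\end{prop}

We also need Iwaniec's bound for Jacobsthal's function \cite{I}: for $N\geq2$ there is an integer $J\ll(\log N)^2$ such that any $J$ consecutive integers include one which is coprime to $N$.

\begin{cor}\label{jac}
If $\gcd(\alpha,\beta,N)=1$, then any $J$ consecutive integers include a $\tau$ for which $\alpha+\beta\tau$ is coprime to $N$.
\end{cor}

\begin{proof}
Let $N_1$ be the largest divisor of $N$ coprime to $\beta$. A prime dividing both $N$ and $\beta$ never divides $\alpha+\beta\tau$. Modulo $N_1$ we have $\alpha+\beta\tau\equiv\beta(\tau+\tau_0)$ for some integer $\tau_0$. So it suffices to choose $\tau+\tau_0$ coprime to $N$.
\end{proof}

\section{The construction}

Let $\Delta$ be a symmetric lattice polygon, and write $\gamma=\gamma(\Delta)$ and $n=n(\Delta)$. Let $v_i=e_iu_i$ with $u_i$ primitive and $e_i\geq1$. For $c_1,\ldots,c_k\in\Q\setminus\{\pm2\}$ set
$$
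F_i=\chi^{v_i}+\chi^{-v_i}-c_i,\qquad F=F_1\cdots F_k .
$$
The Newton polygon of $F-t$ is the Minkowski sum of the segments from $-v_i$ to $v_i$, which is $2\Delta$. Let $X_t$ be the closure of $\{F=t\}$ in the corresponding toric surface.

On each of the two edges parallel to $v_i$, the terms of $F-t$ form a monomial times $F_i$. As $c_i\neq\pm2$, the roots of $z^{e_i}+z^{-e_i}-c_i$ are simple. So Proposition \ref{toric} applies for every $t$. Let $D_i$ be the sum of the boundary points of $X_t$ belonging to these two edges. It is defined over $\Q$ and does not depend on $t$.

By generic smoothness, the set $B$ of those $t\neq0$ for which $X_t$ is smooth is a dense open subset of the affine line. The genus $g_\Delta$ of these curves is the number of interior lattice points of $2\Delta$. These include the origin and the vertices of $\Delta$, so Pick's formula gives
\begin{equation}\label{genus}
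5\leq g_\Delta\leq 4\area(\Delta).
\end{equation}

Define integers $\varphi_j$, $j\in\Z$, by $\varphi_0=0$ and $\varphi_j-\varphi_{j-1}=a_j/\gamma$. Then $\varphi_{j+k}=\varphi_j+n$. We consider the function
$$
U=\prod_{j=1}^kF_j^{\varphi_j}.
$$

\begin{lem}\label{divisible}
There are integers $b_1,\ldots,b_k$ such that $\dv U=n\sum_i b_iD_i$ on $X_t$ for all $t\in B$.
\end{lem}

\begin{proof}
Since $\prod_jF_j=t\neq0$, the $F_j$ have no zeros or poles on the part of $X_t$ inside the torus. At a point of $D_i$, Proposition \ref{toric} shows that $F_j$ has order $-|[u_i,v_j]|$ for $j\neq i$. The product being constant, $F_i$ has order $\sum_{j\neq i}|[u_i,v_j]|$ there. Hence $U$ has the same order at all points of $D_i$, namely
$$
o_i=\sum_{j=1}^k|[u_i,v_j]|\,(\varphi_i-\varphi_j).
$$
Both $|[u_i,v_j]|$ and the class of $\varphi_j$ modulo $n$ have period $k$ in $j$. Moreover $[u_i,v_j]>0$ for $i<j<i+k$. Therefore
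$$
o_i\equiv-[u_i,\sigma_i]\pmod n,\qquad\text{where}\quad \sigma_i=\sum_{j=i+1}^{i+k-1}(\varphi_j-\varphi_i)\,v_j .
$$
Now substitute $v_j=p_{j+1}-p_j$, sum by parts, and apply Lemma \ref{key}:
$$
\sigma_i=np_{i+k}-\frac1\gamma\sum_{j=i+1}^{i+k}a_jp_j
=-np_i-\frac{w_i-w_{i+k}}{\gamma}=-np_i-\frac{2w_i}{\gamma}.
$$
As $w_i$ is parallel to $u_i$, we obtain $[u_i,\sigma_i]=-n[u_i,p_i]$. So $n$ divides $o_i$.
\end{proof}

\begin{thm}\label{torsion}
For every $t\in B(\Q)$, the divisor $E=\sum_ib_iD_i$ defines a point of $JX_t(\Q)$ of order exactly $n(\Delta)$.
\end{thm}

\begin{proof}
By Lemma \ref{divisible}, $E$ defines a section of the $n$-torsion of the relative Jacobian over $B$. This group scheme is finite and \'etale, so the order of the section is the same in every fibre. We compute it on the generic fibre. This is a curve over $\Q(t)$ with function field $\Q(x,y)$, where $t=F$.

Suppose that $(n/\ell)E$ is principal on the generic fibre for some prime $\ell$ dividing $n$, say equal to $\dv V$. Then $U/V^\ell$ has trivial divisor, so
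$$
U=R(F)\,V^\ell\qquad\text{with } R\in\Q(t)^*,\quad V\in\Q(x,y)^* .
$$
The zero divisors of the $F_j$ on the torus are reduced, and they have no common components, since the $v_j$ are pairwise non-parallel. Taking orders along a component of $\{F_j=0\}$ gives
$$
\varphi_j\equiv\ord_{t=0}R\pmod\ell\qquad\text{for } j=1,\ldots,k .
$$
Since $\varphi_k=n\equiv0$, all the $\varphi_j$ are divisible by $\ell$, and hence so are all the $a_j/\gamma$. This contradicts the definition of $\gamma$.
\end{proof}

Together with \eqref{genus}, this proves Theorem \ref{thm1.2} (a). For later use we specify the constants $c_i$.

\begin{prop}\label{vary}
The $c_i$ can be chosen so that every $X_t$, $t\in B(\Q)$, has a rational point, and so that these curves fall into infinitely many isomorphism classes over $\overline\Q$.
\end{prop}

\begin{proof}
Take $c_1=2^{e_1}+2^{-e_1}$. Then $D_1$ contains a rational point, given by $\chi^{u_1}=2$.

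Over $\overline\Q$, each $\{F_i=0\}$ is a disjoint union of translates of a one-dimensional subtorus. For different $i$ these subtori are different, so the translates meet transversally. Choose $c_2,\ldots,c_k$ successively, each outside a finite set, so that no three of the $F_i$ have a common zero. Then $X_0$ is a nodal curve all of whose components are rational. The stable limit of $X_t$ at $t=0$ is therefore singular, and the moduli map $B\to\mathcal M_{g_\Delta}$ is not constant. So it has finite fibres.
\end{proof}

\begin{rem}
Up to the factors $e_i$, the divisors of the $F_j$ form the Laplacian matrix of the complete graph with edge weights $|[v_i,v_j]|$. The torsion of the cokernel of such a matrix is familiar from the theory of component groups of Jacobians (see \cite{Lo}). Lemma \ref{divisible} exhibits a function on this graph which is harmonic modulo $n$.
\end{rem}

\section{The main example}

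For $m\geq2$ let $\Delta_m$ be the symmetric lattice polygon with vertices $\pm(j,m^2-j^2)$, $-m<j\leq m$. The edge from the vertex with parameter $j+1$ to the one with parameter $j$ has vector $(-1,2j+1)$ and determinant
$$
\mu_j=m^2+j(j+1).
$$
With all $c_i=0$, equation \eqref{eq1.1} becomes
\begin{equation}\label{parabola}
\prod_{j=-m}^{m-1}\left(\frac{y^{2j+1}}{x}+\frac{x}{y^{2j+1}}\right)=t .
\end{equation}

\begin{ex}
For $m=2$ the vertices $(2,0),(1,3),(0,4),(-1,3)$ have weights $\frac16,\frac1{12},\frac18,\frac1{12}$. So $\gamma=\frac1{24}$ and $n=11$. Here $U=F_1^4F_2^6F_3^9F_4^{11}$, and
$$
\dv U=-66D_1-22D_2+22D_3+66D_4 .
$$
Note that $11$ divides none of the determinants $6,4,4,6$.
\end{ex}

\begin{prop}
We have $n(\Delta_m)\geq m^{2m-4}/(2m-1)!$. For large $m$ and all but finitely many $t\in\Q$, the Jacobian of the curve \eqref{parabola} has a rational torsion point of order greater than $\exp(g^{1/3}/4)$, where $g$ is the genus of the curve.
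\end{prop}

\begin{proof}
For $|j|<m$ the vertex with parameter $j$ has weight $2/(\mu_{j-1}\mu_j)$. Hence $2/\mu_j\in\gamma\Z$ for $0\leq j<m$. By partial fractions,
$$
\frac1{\mu_0\cdots\mu_{m-1}}=\sum_{j=0}^{m-1}\frac{1}{\mu_j\prod_{i\neq j}(\mu_i-\mu_j)},
$$
where $i$ runs from $0$ to $m-1$. Since $\mu_i-\mu_j=(i-j)(i+j+1)$, the product over $i\neq j$ equals $\pm(m-1-j)!\,(m+j)!/(2j+1)$. This integer divides $(2m-1)!$. It follows that $2(2m-1)!/(\mu_0\cdots\mu_{m-1})$ lies in $\gamma\Z$, so that $\gamma\leq2(2m-1)!/m^{2m}$.

The vertex with $j=0$ shows that $A(\Delta_m)\geq2/m^4$, which gives the first assertion. By Stirling's formula and $(e/2)^2>9/5$, we get $n(\Delta_m)>(9/5)^m$ for large $m$. Finally $\area(\Delta_m)\leq8m^3/3$, so $g\leq32m^3/3$ by \eqref{genus}. Now apply Theorem \ref{torsion}.
\end{proof}

\section{Polygons with prescribed index}

In this section we prove Theorem \ref{thm1.2} (b). We represent a given residue class by a sum of fractions with small denominators. This is related to a question of Erd\H{o}s and Graham on sums of reciprocals modulo a prime (see \cite{C}). In our setting the Chinese remainder theorem is enough.

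\subsection{Adding a vertex}

\begin{lem}\label{add}
Let $p,p'$ be consecutive vertices of a symmetric polygon, let $\mu=[p,p']>0$, and let $K$ be a positive integer. Suppose that the weights of $p$ and $p'$ exceed $1/(K\mu)$. Then inserting the vertices $\pm p^*$, where
$$
p^*=\frac{K}{2K-1}(p+p'),
$$
gives a symmetric polygon. The weight of $p^*$ is $(2K-1)/(K^2\mu)$, the weights of $\pm p$ and $\pm p'$ decrease by $1/(K\mu)$, and the other weights are unchanged. In particular, $A$ decreases by $1/(K^2\mu)$.
\end{lem}

\begin{proof}
Both new edges have determinant $K\mu/(2K-1)>0$. The vector $w=(p'-p)/\mu$ of the old edge is replaced by
$$
w+\frac{p}{K\mu}\qquad\text{and}\qquad w-\frac{p'}{K\mu}.
$$
Lemma \ref{key} now gives the stated weights. They are positive, so the new polygon is convex. The change in $A$ is $(2K-1)/(K^2\mu)-2/(K\mu)=-1/(K^2\mu)$.
\end{proof}

\subsection{The initial polygon}

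Replacing $N$ by a bounded multiple, we may assume that $N$ is large. Put $z=6\log N$. Let $\mathcal Q$ be the set of primes $q\leq z$ not dividing $N$, let $h=|\mathcal Q|$, and let $Q$ be the product of these primes. By Chebyshev's estimates, the product of all primes up to $z$ is at least $e^{z/2}=N^3$, and $h\ll z/\log z$. In particular
\begin{equation}\label{Q}
Q\geq N^2 .
\end{equation}
Let $b$ be the integer with $z\leq2^b<2z$, and put $M=b(h+1)+1$. We label the indices $j=1,\ldots,M-1$ by the pairs $(q,i)$ with $q\in\mathcal Q\cup\{1\}$ and $0\leq i<b$, and we set
$$
L_j=2^{b-i}q\qquad\text{if $j$ has label }(q,i).
$$
With $J$ as in Corollary \ref{jac}, put $T=J+4^b$. Choose a prime $H$ with $M^2<H\leq2M^2$, and an integer $\Lambda$ coprime to $N$ with $8H^2T\leq\Lambda<8H^2T+J$. Then
\begin{equation}\label{sizes}
M\ll\log N,\qquad T\ll(\log N)^2,\qquad \Lambda\ll M^4T .
\end{equation}

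\begin{lem}\label{initial}
There is a symmetric lattice polygon $\Delta'$ with consecutive vertices $s_1,s_1',\ldots,s_M,s_M',-s_1,-s_1',\ldots$ such that:

{\em (a):} $[s_j,s_j']=\Lambda L_j$ for $1\leq j\leq M$, where $L_M$ is an integer with $1\leq L_M\leq2T$;

{\em (b):} the determinants of the edges other than $\pm s_js_j'$ are coprime to $N$;

{\em (c):} $\area(\Delta')\leq4\Lambda^2/((M-1)H)$;

{\em (d):} if $K>16\Lambda/(M-1)$, the weights of $s_j$ and $s_j'$ exceed $1/(K\Lambda L_j)$.
\end{lem}

\begin{proof}
For $1\leq j\leq M$ let $d_j=(-j,H-j^2)$. These vectors are primitive, since $H$ is a prime greater than $j$. They lie in the upper half-plane and satisfy
$$
[d_j,d_i]=(i-j)(H+ij),
$$
so they are in counterclockwise order. Consider the symmetric polygon
$$
\Pi=\{s\in\R^2 : |[s,d_j]|\leq\Lambda\ \text{ for } j=1,\ldots,M\}.
$$
The inequalities for $j=1$ and $j=M$ alone show that $\area(\Pi)$ satisfies the bound in (c).

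On the line $[s,d_j]=\Lambda$ take the segment
$$
I_j=\left\{\frac{\Lambda}{H+j^2}(1,2j)+\tau d_j : |\tau|\leq T\right\}.
$$
For $s\in I_j$ and $i\neq j$ we have
$$
[s,d_i]=\Lambda-\frac{\Lambda(i-j)^2}{H+j^2}+\tau(i-j)(H+ij).
$$
The fraction lies between $\Lambda(i-j)^2/(2H)$ and $\Lambda$. The last term has absolute value at most $2HT|i-j|\leq\Lambda|i-j|/(4H)\leq\Lambda/4$. Hence
\begin{equation}\label{gap}
|[s,d_i]|\leq\Lambda-\frac{\Lambda}{4H}\qquad\text{for } s\in I_j,\ i\neq j .
\end{equation}
So $I_1,\ldots,I_M,-I_1,\ldots,-I_M$ lie in the interiors of the successive edges of $\Pi$. Each $I_j$ contains at least $2T$ lattice points, in arithmetic progression with difference $d_j$.

Let $s$ be a lattice point of some $\pm I_i$, and let $s_0$ be a lattice point of $I_j$. No prime $\ell$ dividing $N$ divides both $[s,s_0]$ and $[s,d_j]$. Indeed, $s_0$ and $d_j$ form a basis modulo $\ell$, because $[s_0,d_j]=\Lambda$, and $s$ is non-zero modulo $\ell$, because $[s,d_i]=\pm\Lambda$. By Corollary \ref{jac}, any $J$ consecutive lattice points of $I_j$ therefore include one whose determinant with $s$ is coprime to $N$.

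Let $s_1$ be the first lattice point of $I_1$. For $j=1,\ldots,M-1$ in turn, put $s_j'=s_j+L_jd_j$, and choose $s_{j+1}$ among the first $J$ lattice points of $I_{j+1}$ so that $[s_j',s_{j+1}]$ is coprime to $N$. We have $s_j'\in I_j$, since $J+L_j\leq T$. Finally, choose $s_M'$ among the last $J$ lattice points of $I_M$ so that $[s_M',-s_1]$ is coprime to $N$, and define $L_M$ by $s_M'=s_M+L_Md_M$.

Let $\Delta'\subset\Pi$ be the convex hull of the points $\pm s_j,\pm s_j'$. It meets the line $[s,d_j]=\Lambda$ exactly in the segment $s_js_j'$, so all these points are vertices. Assertions (a), (b) and (c) hold by construction.

For (d), let $s$ be the vertex preceding $s_j$. By \eqref{weight}, the weight of $s_j$ is
$$
\frac{[s_j-s,L_jd_j]}{[s,s_j]\,\Lambda L_j}.
$$
By \eqref{gap} the numerator is at least $\Lambda/(4H)$. Moreover $[s,s_j]\leq\area(\Delta')$, since $\Delta'$ contains both the triangle with vertices $0,s,s_j$ and its negative. So by (c) the weight is at least $(M-1)/(16\Lambda^2L_j)$, as required. The same argument applies to $s_j'$ and the vertex following it.
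\end{proof}

\subsection{The congruence}

\begin{proof}[Proof of Theorem \ref{thm1.2} (b)]
Let $\Delta'$ be as in Lemma \ref{initial}, and let $K$ be the least multiple of $L_M$ exceeding $16\Lambda/(M-1)$. By \eqref{sizes} we have $K\ll M^3T$. Put
$$
\delta=\frac1{2^b\Lambda K^2},\qquad N'=2^b(2K-1)N .
$$
Let $\mathcal R\subset\Q$ be the ring of fractions whose denominator is coprime to $N$.

Each weight of $\Delta'$ is an integer divided by $\Lambda L_j\nu$, for some $j$ and some $\nu$ coprime to $N$. We have $2^b/L_j\in\mathcal R$ for $j<M$, and $L_M$ divides $K$. Hence $A(\Delta')/\delta\in\mathcal R$.

As $N$ is large, \eqref{Q} and \eqref{sizes} give $Q\geq N'$. The map $\Z/N'\Z\to\mathcal R/N'\mathcal R$ is surjective and $Q$ is a unit of $\mathcal R$. So there is an integer $m$ with $hQ\leq m<(h+1)Q$ and
\begin{equation}\label{cong}
\frac{A(\Delta')}{\delta}-\frac mQ\in N'\mathcal R .
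\end{equation}
By the Chinese remainder theorem there are integers $m_q$ with $0\leq m_q<q$ for $q\in\mathcal Q$, and an integer $m_1$, such that
$$
\frac mQ=m_1+\sum_{q\in\mathcal Q}\frac{m_q}{q}.
$$
The choice of the range for $m$ forces $1\leq m_1\leq h$. Thus every $m_q$, including $m_1$, is less than $2^b$.

Let $S$ be the set of those $j<M$ whose label $(q,i)$ is such that $2^i$ occurs in the binary expansion of $m_q$. Apply Lemma \ref{add} to each edge $s_js_j'$ with $j\in S$. This is possible by Lemma \ref{initial} (d), since these edges and their negatives are pairwise disjoint. Let $\Delta''$ be the resulting symmetric polygon. The edge with label $(q,i)$ lowers $A$ by $1/(K^2\Lambda L_j)=\delta\,2^i/q$. So by \eqref{cong},
$$
A(\Delta'')=A(\Delta')-\delta\,\frac mQ\ \in\ N'\delta\,\mathcal R .
$$
Since $m_1\geq1$, some $j\in S$ has a label $(1,i)$, and the vertex added there has weight $2^i(2K-1)\delta$. Hence $2^b(2K-1)\delta\in\gamma(\Delta'')\Z$. It follows that
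$$
n(\Delta'')\in N\mathcal R\cap\Z=N\Z .
$$

Finally, $\Delta=(2K-1)\Delta''$ is a symmetric lattice polygon with the same index, and it is contained in $2K\Delta'$. By Lemma \ref{initial} (c) and \eqref{sizes},
$$
\area(\Delta)\ll K^2\,\frac{\Lambda^2}{M^3}\ll M^{11}T^4\ll(\log N)^{19}. \qedhere
$$
\end{proof}

\section{Coverings and fibre products}

By Theorem \ref{thm1.2} and Proposition \ref{vary}, there is an absolute constant $\kappa$ with the following property. For every $N\geq2$ there is an integer $g_0$ with
$$
5\leq g_0\leq\tfrac14\kappa(\log N)^{19}
$$
such that infinitely many curves $X$ of genus $g_0$ over $\Q$, pairwise non-isomorphic over $\overline\Q$, have a rational point $P$ and a point of order $N$ in $JX(\Q)$. Here we take a suitable multiple of the point of order $n(\Delta)$.

\begin{proof}[Proof of Theorem \ref{thm1.1}]
Let $g\geq3g_0$ and put $d=g-2g_0+1\geq g_0+1$. The linear system $|2dP|$ on $X$ is very ample, so it contains a reduced divisor defined over $\Q$. This divisor is the branch locus of a double covering $Y\to X$ over $\Q$, and $Y$ has genus $2g_0-1+d=g$.

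The pull-back $JX\to JY$ is injective. Indeed, a non-zero element of its kernel would define a non-trivial \'etale covering of $X$ through which $Y\to X$ factors. So $JY(\Q)$ has a point of order $N$. By the theorem of de Franchis--Severi, a given curve covers only finitely many curves of genus at least $2$. Hence we obtain infinitely many isomorphism classes of curves $Y$ over $\overline\Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.3}]
By Riemann--Roch, applied to $(g_0+1)P$, there is a covering $X\to\P^1$ over $\Q$ of degree $d\leq g_0+1$. Composing it with suitable elements of $\mathrm{PGL}_2(\Q)$ gives coverings $f_1,\ldots,f_r$ with pairwise disjoint branch loci. As in \cite{CLRR}, we form their fibre product: put $Z_1=X$, mapping to $\P^1$ by $f_1$, and $Z_i=Z_{i-1}\times_{\P^1}X$, using $f_i$ on the second factor.

Each $Z_i$ is smooth, because the branch loci are disjoint. It is the preimage of the diagonal under a finite map $Z_{i-1}\times X\to\P^1\times\P^1$, so it is an ample divisor. By the Lefschetz hyperplane theorem, $Z_i$ is geometrically connected and its first integral homology surjects onto that of $Z_{i-1}\times X$. Therefore $JZ_{i-1}\times JX\to JZ_i$ is injective.

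For $Z=Z_r$ we obtain an embedding $(JX)^r\to JZ$ over $\Q$. So $JZ(\Q)$ contains $(\Z/N\Z)^r$, and hence every abelian group of exponent $N$ with $r$ generators. The Riemann--Hurwitz formula gives
$$
2g_Z-2=-2d^r+rd^{r-1}(2g_0-2+2d),
$$
so that $g_Z\leq2r(g_0+1)^r\leq(4g_0)^r\leq\kappa^r(\log N)^{19r}$.
\end{proof}

\end{document}
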